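\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\up}{\operatorname{up}}
\newcommand{\dd}{\operatorname{dd}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ta}{{\tilde a}}

\begin{document}
\title{The range of continuity of SLE$_\kappa$ in $\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Drive the chordal Loewner equation by $\sqrt\kappa B$, using one Brownian motion $B$ for all $\kappa$. We prove that almost surely the SLE$_\kappa$ curves exist for all $\kappa\in[0,4]\cup[32/3,\infty)$ and, in the capacity parameterization, depend continuously on $\kappa$ in this set. Both thresholds are sharp: almost surely every subinterval of $(4,32/3)$ contains values of $\kappa$ for which the Loewner chain is not generated by a curve. The set of these values has local Hausdorff dimension $\min\{2-8/\kappa,\,32/\kappa-3\}$.
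\end{abstract}
\maketitle

\section{Introduction and Main Result}

Let $B$ be a standard Brownian motion. For each fixed $\kappa\ge0$ the chordal Loewner chain driven by $\sqrt\kappa B$ is almost surely generated by a curve $\gamma^{(\kappa)}$, the SLE$_\kappa$ path \cite{RS,LSW}. The null set in this statement depends on $\kappa$. One may therefore ask whether a single sample of $B$ produces curves for all $\kappa$ at once, and whether these curves move continuously with $\kappa$. For deterministic driving terms the answer can be negative. Answering a question of Angel, Lind, Marshall and Rohde \cite{LMR} constructed a H\"older-$1/2$ function $\lambda$ such that $c\lambda$ generates a curve exactly when $c\ne\pm1$.

Johansson Viklund, Rohde and Wong \cite{JVRW} proved simultaneous existence and continuity for $\kappa<8(2-\sqrt3)\approx2.1$, and noted that their argument also covers $\kappa>8(2+\sqrt3)\approx29.9$. Friz, Tran and Yuan \cite{FTY} extended the first range to $\kappa<8/3$; see also \cite{BLM}. They also proved continuity in probability at every $\kappa\neq8$, and asked whether the almost sure result holds for all $\kappa$. Beliaev, Shekhar and Margarint \cite{BSM} showed that the welding homeomorphisms are continuous in $\kappa\in[0,4]$, and left open the corresponding statement for the curves. To our knowledge these are the best previous results.

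We determine the exact range, and find that it is not the whole half-line. Let $\mathcal E$ be the random set of $\kappa\ge0$ for which the chain driven by $(\sqrt\kappa B_t,\ t\in[0,1])$ is not generated by a curve, and put
\[
\delta(\kappa)=\min\Big\{2-\frac8\kappa,\ \frac{32}\kappa-3\Big\}.
\]
This function is positive exactly on $(4,32/3)$, and it attains its maximum $1$ at $\kappa=8$.

\begin{thm}\label{main}
The following hold almost surely.
\begin{enumerate}[(a)]
\item For every $\kappa\in[0,4]\cup[32/3,\infty)$ the chain is generated by a curve. On this set of parameters, the curves $(\gamma^{(\kappa)}(t),\ t\in[0,1])$, parameterized by capacity, depend continuously on $\kappa$ in the supremum norm.
\item For every nonempty open interval $J\subset(4,32/3)$,
\[
\dim_H(\mathcal E\cap J)=\sup_{\kappa\in J}\delta(\kappa).
\]
In particular, the closure of $\mathcal E$ is $[4,32/3]$.
\end{enumerate}
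\end{thm}

Thus the behavior found in \cite{LMR} does occur for Brownian motion, and the question in \cite{FTY} has a negative answer. By Fubini's theorem $\mathcal E$ has Lebesgue measure zero, although its dimension is $1$. By scaling, $[0,1]$ may be replaced with any bounded time interval. Away from the endpoints we also obtain joint H\"older continuity in $(t,\kappa)$; see Theorem~\ref{upper}.

The arguments of \cite{JVRW,FTY} use the reverse Loewner flow and a union bound over times. We use the forward flow started from a grid of points, as in Yuan's work \cite{Y} for fixed $\kappa$. The exponential martingales are of the kind introduced in \cite{RS}, and the monotonicity of Bessel processes in their dimension was applied to this problem in \cite{BSM}. The main new step is to measure, along each trajectory of the flow, how far $\kappa$ can move before the trajectory changes. We then compare this distance with the probability of the trajectory at a well chosen intermediate time.

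We have not tried to optimize the H\"older exponents. It would be interesting to know their true values, and how they degenerate at $4$ and at $32/3$.

\subsection{Overview of the paper}
Section~\ref{det} contains three deterministic lemmas. Two of them describe the dependence of the flow on $\kappa$, and the third is a criterion for the absence of a curve. In Section~\ref{prob} we explain where the thresholds come from and prove the main estimate. Section~\ref{cont} gives part (a) of Theorem~\ref{main} and the upper bound in part (b). The exceptional parameters are constructed in Section~\ref{exc}.

\section{Deterministic Loewner Equation}\label{det}

Let $W$ be continuous with $W_0=0$. For $a>0$ and $z\in\overline\HH\setminus\{0\}$ consider
\begin{equation}\label{LE}
\partial_tg_t(z)=\frac a{g_t(z)-W_t},\qquad g_0(z)=z.
\end{equation}
If $a=2/\kappa$, dilation by $\sqrt\kappa$ turns this into the usual Loewner chain driven by $\sqrt\kappa W$, with the same time parameter. We work with \eqref{LE} from now on, and add a superscript $a$ when needed. Objects belonging to a second parameter $\ta$ carry a tilde.

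Write $Z_t=X_t+iY_t=g_t(z)-W_t$, and let $T(z)$ be the lifetime of the solution. The map $z\mapsto Z_t(z)$ is conformal from $H_t=\{z\in\HH:T(z)>t\}$ onto $\HH$, and we denote its inverse by $\hat f_t$. The chain is \emph{generated by} a continuous curve $\gamma$ if $H_t$ is the unbounded component of $\HH\setminus\gamma[0,t]$ for each $t$. By \cite[Theorem 4.1]{RS}, this holds if $\gamma(t)=\lim_{y\downarrow0}\hat f_t(iy)$ exists and is continuous.

We need two standard bounds, valid for times in $[0,1]$ and parameters in a compact subset of $(0,\infty)$. With $\rho(r)=C(\sqrt r+\max_{|s-t|\le r}|W_s-W_t|)$,
\begin{equation}\label{rho}
|Z_t(z)-Z_s(z)|\le\rho(t-s),\qquad s\le t<T(z);
\end{equation}
see \cite[Chapters 3 and 4]{Law}. Next, by \cite[Lemma 2.3]{JVRW}, changing the driving term of the usual equation by at most $\ee$ changes $g_t^{-1}(x+iy)$ by at most $\ee\sqrt{4+y^2}/y$. The $z$- and $t$-derivatives of $g_t^{-1}$ are $O(y^{-1})$ and $O(y^{-2})$ for $y\le 1$. Hence, for bounded $w\in\HH$,
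\begin{equation}\label{crude}
|\hat f^a_t(w)-\hat f^{\ta}_{s}(w)|\le C(\Im w)^{-2}\big(|a-\ta|+\rho(|t-s|)\big).
\end{equation}

For $t<T(z)$ define
\[
u_t=\int_0^t\frac{ds}{|Z_s|^2},\qquad L_t=\log\frac{|Z_t|}{|g_t'(z)|},\qquad D_t=\max_{r\le s\le t}(L_r-L_s).
\]
We call $D_t$ the \emph{drawdown} of $L$. For $z\in\HH$ let also $\theta_t=\arg Z_t$ and $\Upsilon_t=Y_t/|g_t'(z)|$. We have $g_t'(z)=\exp(-a\int_0^tZ_s^{-2}ds)$ and
\begin{equation}\label{ids}
Y_t=Y_0e^{-au_t},\qquad \Upsilon_t=Y_0\exp\Big(-2a\int_0^t\sin^2\theta\,du\Big),\qquad L_t=\log\frac{\Upsilon_t}{\sin\theta_t}.
\end{equation}
For real $z>0$ we have $L_t=\log X_t+au_t$.

The first lemma says that a trajectory tolerates a change of $a$ of size about $e^{-D_t}$.

\begin{lem}\label{stab}
For each $\bar a<\infty$ there is $c>0$ with the following property. Let $a,\ta\in(0,\bar a]$, $z\in\HH$, $t<T(z)$ and $U\ge\max\{1,u_t\}$. If $|\ta-a|\le cU^{-2}e^{-D_t}$, then $t<\tilde T(z)$, and on $[0,t]$ each of $u$, $L$, $\log\Upsilon$, $\log|Z|$ changes by at most $1$ when $a$ is replaced by $\ta$.
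\end{lem}

\begin{proof}
The difference $E=\tilde Z-Z$ satisfies
\begin{equation}\label{diff}
\dot E=\frac{\ta-a}{\tilde Z}-\frac{aE}{Z\tilde Z},\qquad E_0=0.
\end{equation}
Fix a small $\ee\in(0,1/2)$ and suppose that $|E|\le\ee|Z|/U$ on $[0,s]$. Then $\int_0^s|(Z\tilde Z)^{-1}-Z^{-2}|\le2\ee$. So for $r\le s$ the modulus of $\exp(-a\int_r^s(Z\tilde Z)^{-1})$ is at most $e^{\bar a}|g_s'(z)/g_r'(z)|$. Solving \eqref{diff} gives
\[
\frac{|E_s|}{|Z_s|}\le2e^{\bar a}|\ta-a|\int_0^se^{L_r-L_s}\,du_r\le\frac{2e^{\bar a}c}U.
\]
For small $c$ this is less than $\ee/(2U)$. By continuity, $|E|\le\ee|Z|/U$ holds on all of $[0,t]$, and in particular $t<\tilde T(z)$. It follows that $\log|Z|$, $u$, $au$ and $a\int Z^{-2}$ change by $O(\ee+c)$. These determine the remaining quantities.
\end{proof}

The second lemma is a converse on the real line. Start two flows at $z=1$, with parameters $0<a<\ta\le1$. By comparison, $X\le\tilde X$, $u\ge\tilde u$ and $T\le\tilde T$.

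\begin{lem}\label{sep}
Let $t_0<t_1<T$ and $\Delta_t=(u_t-u_{t_0})-(\tilde u_t-\tilde u_{t_0})$. Suppose that for some $c\in(0,1]$ and $M\ge1$,
\[
\log(\tilde X_t/X_t)\ge c\Delta_t-M,\qquad t_0\le t\le t_1.
\]
Then there is $K=K(c)$ such that, whenever $t\ge t_0$ and $\tilde u_t\le\tilde u_{t_1}-1$,
\[
\Delta_t\le KM,\qquad(\ta-a)\int_{t_0}^te^{\tilde L_r-\tilde L_t}\,d\tilde u_r\le e^{KM}.
\]
\end{lem}

\begin{proof}
Put $\chi=2c\Delta-2M$. Since $d\Delta/d\tilde u=(\tilde X/X)^2-1$, we have $d\chi/d\tilde u\ge2c(e^\chi-1)$. If $\chi_t\ge\log(2/c)$, then $d\chi/d\tilde u\ge ce^\chi$ from time $t$ on, and $\chi$ blows up before $\tilde u$ has increased by $1$. This is impossible, which proves the first bound.

For the second bound, use $a/(X\tilde X)\le\ta\tilde X^{-2}+\dot\Delta$ and $E_{t_0}\ge0$ in \eqref{diff}:
\[
\tilde X_t>E_t\ge(\ta-a)e^{-\Delta_t}\int_{t_0}^te^{-\ta(\tilde u_t-\tilde u_r)}\tilde X_r\,d\tilde u_r.
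\]
Now divide by $\tilde X_t$.
\end{proof}

The third lemma describes a chain that repeatedly almost encloses a neighborhood of $1$, and then enters the enclosed region again.

\begin{lem}\label{nocurve}
Consider the flow from $z=1$. Suppose that $T=T(1)<\infty$, that $L$ is bounded below, and that
\[
\int_0^Te^{-L_t}\,du_t<\infty,\qquad\liminf_{t\uparrow T}L_t<\limsup_{t\uparrow T}L_t=\infty.
\]
Then the chain is not generated by a curve on $[0,T]$.
\end{lem}

\begin{proof}
Let $V=e^{-L}$. For $z\in\HH$ put $G_t=(Z_t(z)-Z_t(1))/g_t'(1)$. Then $G_0=z-1$ and
\[
Z_t(z)=Z_t(1)(1+G_tV_t),\qquad\frac d{du}\frac1G=-\frac{aV}{1+GV}.
\]
As long as $|GV|\le1/2$, we get $|1/G_t-1/G_0|\le2a\int_0^TV\,du$. Since $V$ is bounded, this persists for all $t<T$ if $z$ is close enough to $1$. So a fixed half-disc centered at $1$ lies in $H_t$ for all $t<T$. Fix $z=1+iy$ with $y$ small. Then $G_t=iy(1+O(y))$, so $\theta_t(z)$ is comparable to $yV_t$, uniformly in $t$. Hence $\theta_t(z)$ has no limit as $t\uparrow T$.

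Suppose that a curve $\gamma$ generates the chain. It avoids the half-disc before time $T$, so $\gamma(T)\ne z$. Let $s<t<T$. Recall that $\theta_t(z)/\pi$ is the probability that $Z_t$ has a negative limit at the exit from $H_t$ of a planar Brownian motion started at $z$.

Assume that this Brownian motion avoids $\gamma[s,T]$ up to and including its exit from $H_s$. Then it exits $H_t$ at the same moment. Let $x\ne0$ be the limit of $Z_s$ at the exit. Since $\partial H_s$ is locally connected, $\hat f_s$ is continuous on $\overline\HH$, and so it maps a small half-disc at $x$ into $H_t$. The real flow started at $x$ at time $s$ therefore survives until time $t$, and it keeps its sign. Thus the limits of $Z_s$ and $Z_t$ at the exit have the same sign.

It follows that $|\theta_t(z)-\theta_s(z)|/\pi$ is at most the probability of hitting $\gamma[s,T]$ no later than the exit from $\HH$. This probability tends to $0$ as $s\uparrow T$, because $\gamma[s,T]$ shrinks to a point different from $z$. So $\theta_t(z)$ converges, a contradiction.
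\end{proof}

\section{Schramm-Loewner Evolution and Probabilistic Estimates}\label{prob}

From now on $W=B$, with its usual filtration $(\mathcal F_t)$. Put $\mu=2a-\frac12$. The values $\kappa=4,\ 8,\ 32/3$ correspond to $a=\frac12,\ \frac14,\ \frac3{16}$ and to $\mu=\frac12,\ 0,\ -\frac18$. Moreover
\[
\delta=\min\{1-2\mu,\ 1+8\mu\}.
\]
For fixed $a$, It\^o's formula gives
\begin{equation}\label{ito}
dL=\mu\cos2\theta\,du-\cos\theta\,|Z|^{-1}dB.
\end{equation}

\subsection{Set-up and strategy}

We begin with a heuristic, which is not used in the proofs. A curve can fail to exist only if, for some $z$, the clock $u$ becomes very large while $\Upsilon$ does not become very small. By \eqref{ids} and \eqref{ito}, $L$ is then essentially a Brownian motion with drift $\mu$ that stays bounded below. Moving a distance $d$ against the drift has probability $e^{-2|\mu|d}$. On the other hand, by Lemmas~\ref{stab} and~\ref{sep}, a drawdown of size $d$ produces about $e^d$ essentially different values of $a$.

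If $\mu>0$, descents are what costs, and the balance changes at $2\mu=1$. If $\mu<0$, climbs are what costs, and each climb must be paid for before the next descent creates new values of $a$. Excursions of heights $d_1<d_2<\cdots$ are then sustainable if
\[
2|\mu|(d_1+\dots+d_{k+1})<d_k\quad\text{for all large }k.
\]
For $d_k=r^k$ this reads $2|\mu|r^2<r-1$. The best choice is $r=2$, which gives $|\mu|<1/8$.

Now for the definitions. Let $I\subset(0,\infty)\setminus\{1/4\}$ be a compact interval, possibly a single point, and let $A\ge4$. For an integer $h\ge2$ let $\Lambda_h$ be the set of points of $e^{-h}\mathbb Z^2\cap\HH$ of modulus at most $e^h$, so that $\#\Lambda_h\le9e^{4h}$. A pair $(a,t)\in I\times[0,1]$ is \emph{$h$-bad} for $z\in\Lambda_h$ if $t<T^a(z)$ and
\[
\Upsilon_t\ge e^{-h},\qquad\max_{s\le t}|Z_s|\le e^h,\qquad Ah/2\le au_t\le2Ah.
\]
It is \emph{$h$-bad at the tip} if also $\sin\theta_t\ge1/2$. The next lemma is a version of the grid argument in \cite{Y}.

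\begin{lem}\label{grid}
Given $R$, there is a random $h_0$ such that the following holds for all $h_1\ge h_0$ and $(a,t)\in I\times[0,1]$. If $(a,t)$ is not $h$-bad for any $h\ge h_1$ and $z\in\Lambda_h$, then
\begin{equation}\label{der}
|(\hat f^a_t)'(w)|\le C(\Im w)^{-1+1/A}\qquad\text{for }|w|\le R,\quad0<\Im w\le e^{-Ah_1},
\end{equation}
with $C$ universal. If we only exclude pairs that are bad at the tip, then \eqref{der} holds for purely imaginary $w$.
\end{lem}

\begin{proof}
Let $y=\Im w$ and choose $h\ge h_1$ with $e^{-A(h+1)}<y\le e^{-Ah}$. Suppose that $y|\hat f_t'(w)|\ge C'e^{-h}$ for a large universal $C'$. By Koebe's theorems, the point $z\in e^{-h}\mathbb Z^2$ nearest to $\hat f_t(w)$ lies in $H_t$ and satisfies $|Z_t(z)-w|\le y/10$ and $\Upsilon_t(z)\ge e^{-h}$. By \eqref{rho}, $\max_{s\le t}|Z_s(z)|\le e^h$ if $h_0$ is large. Also $au_t=\log(Y_0/Y_t)\in[Ah/2,2Ah]$. So $(a,t)$ is $h$-bad for $z$, and it is bad at the tip if $w=iy$. Hence $y|\hat f_t'(w)|<C'e^{-h}\le C'ey^{1/A}$.
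\end{proof}

\subsection{Probabilistic estimates}

In this subsection $K$ denotes positive constants that depend only on $I$, while $C$ may depend on everything except $h$ and $z$.

\begin{lem}\label{mart}
Fix $a\in I$, $z\in\Lambda_h$ and a predictable process $\lambda$ with $|\lambda|\le\max\{1,2|\mu|\}$. Put
\[
Q_t=\int_0^t\lambda\,dL-\int_0^t\big(\mu\lambda+\tfrac12\lambda^2\big)\,du.
\]
Then for all real $x$,
\[
\PP\big(\Upsilon_t\ge e^{-h-1}\text{ and }Q_t\ge x\text{ for some }t<T(z)\big)\le e^{Kh-x}.
\]
\end{lem}

\begin{proof}
By \eqref{ito}, $\exp(Q_t+\int_0^t(2\mu\lambda+\frac12\lambda^2)\sin^2\theta\,du)$ is a positive local martingale on $[0,T(z))$ that starts at $1$. If $\Upsilon_t\ge e^{-h-1}$, then $\int_0^t\sin^2\theta\,du\le(2h+1)/(2a)$ by \eqref{ids}. Now apply the maximal inequality.
\end{proof}

The threshold $32/3$ enters through the next lemma. A \emph{walk} is a sequence of integers $x_0,x_1,\ldots\ge-1$ with steps $\pm1$ and $x_0\le1$. Let $\up(n)$ be the number of upward steps among the first $n$, and let $\dd(n)=\max_{i\le j\le n}(x_i-x_j)$.

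\begin{lem}\label{comb}
Let $b>1/4$ and $K_1>0$. There is $n_0$ such that every walk with $n_0$ steps satisfies $b\up(n)\ge\dd(n)+K_1$ for some $n\le n_0$.
\end{lem}

\begin{proof}
If not, K\"onig's lemma gives an infinite walk with $b\up(n)<\dd(n)+K_1$ for all $n$. The walk is bounded below, so $\up(n)\to\infty$. Hence $\dd(n)\to\infty$ and the walk is unbounded.

Consider the excursions of the walk below its running maximum, and keep those that are deeper than all earlier ones. Let $d_1<d_2<\cdots$ be their depths, and let $S_k=d_1+\dots+d_k$. Suppose that the $(k+1)$st of them starts at time $n$. Then $\dd(n)=d_k$ and $x_n\ge d_{k+1}-1$, and at least $S_k$ downward steps have been made. So $\up(n)\ge S_{k+1}-2$, and
\[
bS_{k+1}\le S_k-S_{k-1}+K_1+2b.
\]
Divide by $S_k$. We find that $r=\limsup S_{k+1}/S_k$ is finite and satisfies $br\le1-1/r\le r/4$. This contradicts $b>1/4$.
\end{proof}

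\begin{prop}\label{key}
In each of the following cases, $A$ can be chosen so that the stated bound holds for all large $h$ and all $z\in\Lambda_h$.
\begin{enumerate}[(i)]
\item Let $\alpha\in[0,1)$ satisfy $\alpha>\delta$ throughout $I$. The set of $a\in I$ for which some $(a,t)$ is $h$-bad at the tip for $z$ is covered by a random family of intervals $J$ with $\EE\sum|J|^\alpha\le Ce^{-5h}$.
\item If $I=\{a\}$ with $a<1/4$, then $\PP(\text{some $(a,t)$ is $h$-bad for }z)\le Ce^{-5h}$.
\item If $I\subset(0,1/4)$, then
$\EE\Leb\{t:\text{some $(a,t)$ is $h$-bad for }z\}\le Ce^{-5h}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(a,t)$ be bad and put $\xi=L-au$. By \eqref{ids}, $|L_0|\le h$, and on $[0,t]$
\begin{equation}\label{apriori}
-h\le L\le(2A+1)h,\qquad\xi\le\log|Z|\le\xi+2h,\qquad\xi\le h.
\end{equation}
If the pair is bad at the tip, then also $L_t\le h+1$.

For each integer $d\ge1$ fix an $e^{-(d+1)h}$-dense set $I_d\subset I$ with at most $Ce^{(d+1)h}$ points. Suppose that $s\le t$ and $D_s\le dh$. Since $u_t\le Ch$, Lemma~\ref{stab} applies on $[0,s]$ to the point $\ta\in I_d$ nearest to $a$, provided $h$ is large. We say that $\ta$ \emph{shadows} $a$ up to time $s$. In particular $\tilde\Upsilon_s\ge e^{-h-1}$, so Lemma~\ref{mart} is available for $\ta$.

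In (i) we cover $a$ by the interval of length $2e^{-(d+1)h}$ centered at $\ta$. Thus an event that has probability at most $P$ for each $\ta\in I_d$ contributes at most $Ce^{(1-\alpha)(d+1)h}P$ to $\EE\sum|J|^\alpha$.

Now let $d$ be the least positive integer with $D_t\le dh$. Steps 2--4 treat $d>d_0$, where $d_0$ is chosen independently of $A$. Step 1 treats $d\le d_0$ and determines $A$.

\smallskip\noindent\emph{Step 1: $d\le d_0$.}
Shadow by $\ta\in I_{d_0}$ and take $\lambda=-\tilde\mu$. Then
\[
\tilde Q_t=-\tilde\mu(\tilde L_t-L_0)+\tfrac12\tilde\mu^2\tilde u_t\ge(A/K-K)h.
\]
Here we used $\tilde L_t\ge-h-1$ if $\tilde\mu<0$, and $\tilde L_t\le h+2$ if $\tilde\mu>0$ and the pair is bad at the tip. For large $A$, Lemma~\ref{mart} bounds the probability by $e^{-(d_0+6)h}$. This suffices for (i) and (iii). When $I=\{a\}$ no shadowing is needed, so the same estimate holds for all $d$ and proves (ii).

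\smallskip\noindent\emph{Step 2: part (i) for $d>d_0$ and $I\subset(1/4,\infty)$.}
By \eqref{apriori}, $\max_{[0,t]}L>(d-2)h$. Shadow by $\ta\in I_d$. Let $\sigma$ be the first time that $\tilde L\ge(d-2)h-1$, and take $\lambda=-2\tilde\mu1_{(\sigma,\infty)}$. With $\mu_0=\min_I\mu$,
\[
\tilde Q_t=2\tilde\mu(\tilde L_\sigma-\tilde L_t)\ge2\mu_0dh-Kh.
\]
The total contribution is at most $C\sum_{d>d_0}\exp((1-\alpha-2\mu_0)dh+Kh)$. Since $\alpha>1-2\mu_0$, this is at most $Ce^{-5h}$ for large $d_0$.

\smallskip\noindent\emph{Step 3: part (i) for $d>d_0$ and $I\subset(0,1/4)$.}
Let $b_0=\min_I2|\mu|$. The assumption on $\alpha$ says that $b=b_0/(1-\alpha)>1/4$. Apply Lemma~\ref{comb} with this $b$ and a large $K_1$, and take $d_0=n_0+3$.

Let $t_0$ be the first time that $L/h$ is an integer, and let $t_{j+1}$ be the first time after $t_j$ that it is a different integer. Then $x_j=L_{t_j}/h$ is a walk. Since $\max_{[0,t]}L>(d-2)h$, it makes at least $n_0$ steps before time $t$. Let $n\le n_0$ be given by Lemma~\ref{comb}. We have $D_{t_n}\le(\dd(n)+2)h$, so some $\ta\in I_{\dd(n)+2}$ shadows $a$ up to time $t_n$.

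There are finitely many possibilities for $(x_0,\dots,x_n)$; fix one. Let $j_1,\dots,j_k$, where $k=\up(n)$, be the starting levels of its upward steps. With $\sigma_0'=0$, define the stopping times
\begin{align*}
\sigma_i&=\inf\{s\ge\sigma'_{i-1}:\tilde L_s\le j_ih+1\},\\
\sigma_i'&=\inf\{s\ge\sigma_i:\tilde L_s\ge(j_i+1)h-1\}.
\end{align*}
By induction, $\sigma_i'$ comes no later than the end of the $i$th upward step of $L$. Take $\lambda=-2\tilde\mu$ on $\bigcup_i(\sigma_i,\sigma_i']$ and $\lambda=0$ elsewhere. Then $\tilde Q_{t_n}\ge b_0\up(n)(h-2)$. So the contribution of this walk is at most
\[
C\exp\big((1-\alpha)\dd(n)h-b_0\up(n)h+Kh\big)\le C\exp\big(Kh-(1-\alpha)K_1h\big).
\]
This is at most $Ce^{-5h}$ for large $K_1$.

\smallskip\noindent\emph{Step 4: part (iii) for $d>d_0$.}
Shadow by $\ta\in I_d$; then $|\tilde\xi-\xi|\le3$ on $[0,t]$. Choose $r\le s\le t$ with $L_r-L_s>(d-1)h$, and put $k=\lfloor L_r/h\rfloor$. By \eqref{apriori}, $d-2\le k\le2A+1$. Let $\sigma$ be the first time that $\tilde L\ge kh-1$, and let $\sigma'$ be the first later time that $\tilde L\le(k+2-d)h+1$. Then $\sigma'\le t$, and by \eqref{apriori}
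\[
\tilde L_\sigma-\tilde L_{\sigma'}\ge dh-Kh,\qquad\ta\tilde u_\sigma=\tilde L_\sigma-\tilde\xi_\sigma\ge dh-Kh.
\]
With $p=1-2\ta\in(\frac12,1)$ we can write $d\tilde Q=\lambda\,d\tilde\xi+\frac12\lambda(p-\lambda)\,d\tilde u$. Take $\lambda=p/2$ up to $\sigma$, then $\lambda=p-1$ up to $\sigma'$, and $\lambda=p$ afterwards. Let $j\ge-1$ be the integer with $-(j+1)h<\xi_t\le-jh$. Then
\begin{align*}
\tilde Q_t&=p(\tilde\xi_t-\xi_0)-\tfrac p2(\tilde\xi_\sigma-\xi_0)+\tfrac{p^2}8\tilde u_\sigma+\tilde L_\sigma-\tilde L_{\sigma'}\\
&\ge-jh+(1+1/K)dh-Kh.
\end{align*}
Moreover $|\tilde Z_t|\le e^{(2-j)h+1}$ and $\tilde u_t\le Ch$. Since $dt=|\tilde Z|^2d\tilde u$, the times with these two properties have Lebesgue measure at most $Che^{(4-2j)h}$. By Lemma~\ref{mart}, the expected measure associated with given $\ta,d,j,k$ is at most $C\exp(Kh-jh-(1+1/K)dh)$. Summing over $\ta\in I_d$, $j$, $k$ and $d>d_0$ gives at most $Ce^{-5h}$ for large $d_0$.
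\end{proof}

\section{H\"older Regularity and Continuity}\label{cont}

Let $\mathcal K=[0,4]\cup[32/3,\infty)$.

\begin{thm}\label{upper}
The following hold on an event of probability $1$. The chain is generated by a curve for every $\kappa\in\mathcal K$, and $(t,\kappa)\mapsto\gamma^{(\kappa)}(t)$ is continuous on $[0,1]\times\mathcal K$. This map is H\"older continuous on $[0,1]\times J$ for every compact interval $J\subset(0,4)\cup(32/3,\infty)$. Finally, $\dim_H(\mathcal E\cap J)\le\sup_J\delta$ for every nonempty open interval $J\subset(4,32/3)$.
\end{thm}

\begin{proof}[Proof, except at the endpoints]
Let $I$ be a compact interval in $(0,3/16)$ or in $(1/2,\infty)$. Then $\delta<0$ on $I$, so Proposition~\ref{key}(i) applies with $\alpha=0$. It bounds the expected number of covering intervals, and hence the probability that there is any. Sum over $z\in\Lambda_h$ and apply the Borel--Cantelli lemma: almost surely, for large $h$, no pair is $h$-bad at the tip.

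By Lemma~\ref{grid}, $\hat f^a_t(iy)$ converges as $y\downarrow0$ to a limit $\gamma^a(t)$, with error $O(y^{1/A})$ uniformly on $I\times[0,1]$. The limit is continuous, so it generates the chain. By \eqref{crude}, for all $y\in(0,1]$,
\[
|\gamma^a(t)-\gamma^\ta(s)|\le Cy^{1/A}+Cy^{-2}\big(|a-\ta|+|t-s|^{1/3}\big),
\]
with a random $C$. Taking $y$ to be a small power of $|a-\ta|+|t-s|$ gives H\"older continuity.

Next let $I\subset(3/16,1/2)\setminus\{1/4\}$ and $\max_I\delta<\alpha<1$. By Proposition~\ref{key}(i), the sum of $|J|^\alpha$ over all covering intervals, all $z\in\Lambda_h$ and all large $h$ is almost surely finite. So the set of $a$ that are covered for infinitely many $h$ has zero $\alpha$-dimensional Hausdorff measure. For any other $a\in I$, Lemma~\ref{grid} produces a curve as above. Countably many choices of $I$ and $\alpha$ give the dimension bound.

Existence and continuity on $[0,8(2-\sqrt3))$, and in particular at $\kappa=0$, are the main theorem of \cite{JVRW}. It remains to treat $\kappa=4$ and $\kappa=32/3$.
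\end{proof}

\subsection{The endpoints}

Let $a_*\in\{1/2,3/16\}$. By \cite{RS}, almost surely $\gamma^{a_*}(t)=\lim_{y\downarrow0}\hat f^{a_*}_t(iy)$ exists and generates the chain. Let $t_n\to t$ in $[0,1]$, and let $a_n\to a_*$ with $a_n>1/2$, respectively $a_n<3/16$. We must show that $\gamma^{a_n}(t_n)\to\gamma^{a_*}(t)$, on an event that does not depend on these sequences.

Choose $y_n\downarrow0$ so that $z_n=\hat f^{a_n}_{t_n}(iy_n)$ is within $1/n$ of $\gamma^{a_n}(t_n)$. If $t=0$, then $z_n\to0$ by \eqref{rho}. Otherwise, for $s<t$ and large $n$ put $w_n=Z_s^{a_n}(z_n)$. Then $z_n=\hat f_s^{a_n}(w_n)$ and $|w_n|\le y_n+\rho(t_n-s)$. We claim that
\begin{gather}
\omega(r):=\sup_{s\le1}\diam\hat f_s^{a_*}\big(\HH\cap\{|w|<r\}\big)\to0\quad\text{as }r\to0,\label{E1}\\
\hat f_s^{a_n}(w_n)-\hat f_s^{a_*}(w_n)\to0\quad\text{for almost every }s<t.\label{E2}
\end{gather}
Together these give $\limsup|z_n-\gamma^{a_*}(s)|\le\omega(2\rho(t-s))$ for almost every $s<t$. Letting $s\uparrow t$ then completes the proof of Theorem~\ref{upper}.

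\begin{proof}[Proof of \eqref{E1} and \eqref{E2} for $a_*=3/16$]
By Proposition~\ref{key}(ii) and the Borel--Cantelli lemma, \eqref{der} holds for $a=a_*$ uniformly in time. So the maps $\hat f_s^{a_*}$ are uniformly H\"older on bounded sets, which gives \eqref{E1}.

Now apply Proposition~\ref{key}(iii) with $I=[1/8,3/16]$. Almost surely, for almost every $s$, there are only finitely many $h$ for which some pair $(a,s)$ is $h$-bad. For such $s$, \eqref{der} holds uniformly in $a\in I$. Hence $|\hat f^a_s(w)-\hat f^a_s(w+iy)|\le Cy^{1/A}$ for bounded $w$, small $y$ and all $a\in I$. Together with \eqref{crude}, this shows that $\hat f_s^{a_n}\to\hat f_s^{a_*}$ uniformly on bounded subsets of $\HH$.
\end{proof}

\begin{proof}[Proof of \eqref{E1} and \eqref{E2} for $a_*=1/2$]
The curve $\gamma=\gamma^{1/2}$ is almost surely simple and meets $\RR$ only at $0$ \cite[Theorem 6.1]{RS}. By \eqref{rho} and Wolff's length--area lemma \cite[Proposition 2.2]{Pom}, $\hat f_s^{a_*}$ maps some semicircle centered at $0$, of radius in $(r,\sqrt r)$, to a crosscut of length at most $C(\log1/r)^{-1/2}$. Since $\gamma$ is simple, the endpoints of this crosscut are joined in $\RR\cup\gamma[0,s]$ by an arc whose diameter tends to $0$ with $r$, uniformly in $s$. The crosscut and the arc enclose the image of the half-disc. This proves \eqref{E1}.

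By \eqref{crude}, \eqref{E2} follows once we show that $\liminf\Im w_n>0$. Let $m_j=\exp(-2^{j-2})$. For $v\in[0,1]$ consider the two solutions of $dR=dt/(2R)-dB$ with $R_v=\pm2^{-j-1}$. Let $\mathcal V_j$ be the set of $v$ for which one of them reaches modulus $m_j$ during $[v,v+1]$. The process $|R|$ is a two-dimensional Bessel process. It hits $m_j$ before $2^j$ with probability $O(j2^{-j})$, and it reaches $2^j$ within unit time with probability $O(4^{-j})$. Hence almost surely $\sum_j\Leb(\mathcal V_j)<\infty$.

Suppose that $\Im w_n\to0$ along a subsequence, and let $Z$ be the flow from $z_n$ with parameter $a_n$. Give $v\in[s,t_n]$ the \emph{index} $j$ if $2^j\le\log(1/Y_v)<2^{j+1}$. The smallest index tends to infinity with $n$. By \eqref{ids}, $u$ increases by at most $2^{j+1}$ during the times of index $j$. So those among them with $|Z_v|\le2^{-j}$ have Lebesgue measure at most $2^{1-j}$. For large $n$ we can therefore find $v\in[s,t_n]$, of large index $j$, with $|Z_v|>2^{-j}$ and $v\notin\mathcal V_j$.

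Then $|X_v|\ge2^{-j-1}$, say $X_v>0$, and $Y\le m_j^4$ on $[v,t_n]$. Let $R$ be the positive solution started at time $v$. Since $a_n\ge1/2$, whenever $m_j/2\le X\le R$ we have
\[
\frac d{dt}(R-X)\le\frac1{2R}-\frac1{2X}+\frac{Y^2}{2X^3}\le4m_j^5.
\]
As $R>m_j$, it follows that $X\ge R-4m_j^5>m_j/2$ on $[v,t_n]$. This contradicts $X_{t_n}=0$.
\end{proof}

\section{Exceptional Parameters and Proof of Theorem~\ref{main}}\label{exc}

Theorem~\ref{main} follows from Theorem~\ref{upper} and the next result.

\begin{thm}\label{lower}
Almost surely, for every $t>0$ and every nonempty open interval $J\subset(4,32/3)$, the set of $\kappa\in J$ for which the chain is not generated by a curve on $[0,t]$ has Hausdorff dimension at least $\sup_J\delta$.
\end{thm}

We use the second moment method to find parameters for which $L$ follows a prescribed zigzag, and then apply Lemma~\ref{nocurve}.

All flows in this section start at $z=1$, and $a<1/2$. Let $\tau^a$ be the inverse of $u^a$ and put $\ell^a(u)=L^a_{\tau^a(u)}$. For fixed $a$, by \eqref{ito} with $\theta=0$, $\ell^a$ is a Brownian motion with drift $\mu$, started at $0$, in the filtration $(\mathcal F_{\tau^a(u)})$. This is Lamperti's representation of the Bessel process. We have
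\begin{equation}\label{lamp}
X^a_{\tau^a(u)}=e^{\ell^a(u)-au},\qquad\tau^a(u)=\int_0^ue^{2\ell^a(r)-2ar}\,dr\ \uparrow\ T^a<\infty.
\end{equation}
For fixed $a<\ta$,
\begin{equation}\label{strict}
T^a<T^\ta\quad\text{almost surely}.
\end{equation}
Indeed, \eqref{lamp} and the law of large numbers give $\log(T^a-t)\sim-(1-2a)u_t$ as $t\uparrow T^a$. If $T^a=T^\ta$, then $u_t/\tilde u_t\to(1-2\ta)/(1-2a)<1$, which contradicts $u\ge\tilde u$.

\subsection{The construction}

Fix $a_*\in(3/16,1/2)\setminus\{1/4\}$. Let $\mu_*$ be the corresponding drift and $\nu=|\mu_*|$. Then $0<\nu<a_*$. Put
\[
\vartheta=1-\delta(2/a_*)=\begin{cases}8\nu&\text{if }\mu_*<0,\\2\nu&\text{if }\mu_*>0,\end{cases}
\]
so that $\vartheta<1$. Let $\ee$ be small, with $1/\ee$ an integer. Let $I\ni a_*$ be a compact interval with $0<|I|\le\ee^2/2$, so that $|\mu-\mu_*|\le\ee^2$ on $I$. Choose $h\ge1/\ee$ such that a standard Brownian motion $\beta$ satisfies $\PP(\max_{[0,h]}|\beta|\le\ee^2h)\ge1/2$.

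Let $0=v_0<v_1<\cdots$ be multiples of $2h/\ee$ with $v_{k+1}\ge2v_k$, and with $v_1$ large in terms of $\ee$ and $h$. If $\mu_*<0$, take $v_{k+1}=2v_k$ for $k\ge1$. If $\mu_*>0$, the sequence will grow much faster and is chosen below. From now on $K$ denotes constants that depend only on $a_*$. Constants $C$ may also depend on $\ee,h,v_1$, but not on the later $v_k$. Put
\[
\varphi(u)=\nu\dist(u,\{v_0,v_1,\dots\}),\qquad p_k=\tfrac12(v_k+v_{k+1}).
\]
The half-line is the union of the \emph{climbs} $[(1+\ee)v_k,p_k]$ and the \emph{descents} $[p_k,(1-\ee)v_{k+1}]$, for $k\ge0$, and the \emph{dips} $[(1-\ee)v_k,(1+\ee)v_k]$, for $k\ge1$.

We cut the half-line into blocks $[s_{j-1},s_j]$, $j\ge1$. Each dip is one block. If $\mu_*>0$, each climb with $k\ge1$ is one block, called \emph{free}. Everything else is cut into \emph{ordinary} blocks of length $h$. To the $j$th block, with left endpoint $s$, we attach an event $F_j^a$. Write $\ell=\ell^a$.
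\begin{itemize}
\item For an ordinary block, we require $|\ell(u)-\ell(s)-\varphi(u)+\varphi(s)|\le\ee^2h$ on the block.
\item For the $k$th free block, we require $|\ell(u)-\ell(s)-\mu(u-s)|\le\ee^2u$ on the block, and also $T^{a-\eta_k}<\tau^a(p_k)$. The numbers $\eta_k>0$ are chosen below.
\item For the $k$th dip, we require $|\ell-\psi|\le1$ on the block. Here $\psi$ is piecewise linear, with values $\ell(s),\ k,\ -1,\ k,\ \nu\ee v_k$ at the points $s,\ v_k-k^{-2},\ v_k,\ v_k+k^{-2},\ (1+\ee)v_k$.
\end{itemize}

Suppose that $F^a_1,\dots,F^a_n$ occur. Each dip ends with $|\ell-\varphi|\le1$. Hence $|\ell-\varphi|\le2\ee^2(u+h)$ on all climbs and descents in $[0,s_n]$. On those after $p_0$ we have $\varphi(u)\ge\nu\ee u/2$, and so $\ell(u)\ge\nu\ee u/4$. Moreover, the $k$th dip starts at a height in $[\frac12\nu\ee v_k,\frac32\nu\ee v_k]$. Since $v_1$ is large, we may assume that $\ee v_k\ge k^4+4k/\nu$. Then the two outer pieces of $\psi$ have slopes of modulus between $\nu/4$ and $3\nu$. So on the $k$th dip
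\[
\int e^{-\ell}\,du\le Kk^{-2},\qquad\int(\psi'-\mu)^2\,du\le K\ee v_k.
\]
Altogether, on $[0,s_n]$,
\begin{equation}\label{tube}
|\ell-\varphi|\le K\ee(u+h),\qquad\ell\ge-C,\qquad\int e^{-\ell}\,du\le C,\qquad\ell(v_k)\le0.
\end{equation}
Since $\varphi(u)\le\nu u$ and $\nu<a_*$, \eqref{lamp} also gives $\tau^a(s_n)\le t_*$ for a constant $t_*$ independent of $a$ and $n$.

Let $\mathcal G_j^a=\mathcal F_{\tau^a(s_j)}$. Put $q_j^a=1$ for free blocks and $q_j^a=\PP(F_j^a\mid\mathcal G^a_{j-1})$ for the others, and define
\[
N^a_n=\prod_{j=1}^n\frac{1_{F_j^a}}{q_j^a}.
\]
This is a nonnegative $(\mathcal G_n^a)$-supermartingale, jointly measurable in $a$ and the sample point. It is a martingale if $\mu_*<0$.

By the Cameron--Martin formula and symmetry, for piecewise linear $\zeta$ with $\zeta(0)=0$,
\[
\PP\Big(\max_{[0,r]}|\beta-\zeta|\le x\Big)\ge\exp\Big(-\frac12\int_0^r(\zeta')^2\Big)\,\PP\Big(\max_{[0,r]}|\beta|\le x\Big).
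\]
Also $\PP(\max_{[0,r]}|\beta|\le1)\ge e^{-Kr}$ for $r\ge1$. Therefore, on $\{N^a_{j-1}>0\}$,
\begin{equation}\label{cost}
\log\frac1{q_j^a}\le\begin{cases}
(2\nu^2+K\ee)h&\text{for an ordinary block with }\varphi'=-\mu_*,\\
K\ee h&\text{for an ordinary block with }\varphi'=\mu_*,\\
K\ee v_k&\text{for the $k$th dip.}
\end{cases}
\end{equation}

We now complete the choices in the case $\mu_*>0$. Given $v_1,\dots,v_k$, \eqref{cost} provides a deterministic bound $b_k\ge2$ for $N^a$ at the start of the $k$th free block. Put $\eta_k=b_k^{-1/\ee}$. In this block $\EE N^a$ decreases by at most
\[
2e^{-2\ee^4v_k}+b_k\,\PP\big(T^{a-\eta_k}\ge\tau^a(p_k)\big).
\]
The first terms sum to at most $1/4$, since $v_1$ is large. By \eqref{strict} and dominated convergence, we can choose $v_{k+1}$ so large that the average over $a\in I$ of the second term is at most $2^{-k-2}$. We also take $v_2$ large compared with the constants $C$ below. In both cases we obtain
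\begin{equation}\label{first}
\EE\int_IN_n^a\,da\ge|I|/2\qquad\text{for all }n.
\end{equation}

\subsection{The two-parameter estimate}

\begin{lem}\label{second}
For $a<\ta$ in $I$ and all $n\ge1$,
\[
\EE[N^a_nN_n^\ta]\le C(\ta-a)^{-\vartheta-K\sqrt\ee}.
\]
\end{lem}

\begin{proof}
Let $\eta=\ta-a$, and let $m$ be the least index with $\tau^\ta(s_m)\ge\tau^a(s_n)$. Since $u\ge\tilde u$, we have $1\le m\le n$. The index $m$ is a $(\mathcal G_j^\ta)$-stopping time, and $N^a_n$ is $\mathcal G^\ta_m$-measurable. By optional stopping, $\EE[N_n^aN_n^\ta]\le\EE[N^a_nN_m^\ta]$. As $\EE N^a_n\le1$, it suffices to prove
\begin{equation}\label{goal}
\log N_m^\ta\le(\vartheta+K\sqrt\ee)\log(1/\eta)+C\qquad\text{on }\{N_n^aN^\ta_m>0\}.
\end{equation}

Work on this event and put $s=s_{m-1}$. Up to the time $\tau^\ta(s)<\tau^a(s_n)$, both flows obey \eqref{tube}. Let $\Delta=u-\tilde u$ and $c=(a_*-\nu)/2$. Since $\varphi$ is $\nu$-Lipschitz, up to this time we have
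\[
\log(\tilde X/X)=\tilde\ell(\tilde u)-\ell(u)+a\Delta-\eta\tilde u\ge c\Delta-K\ee s-C.
\]
Apply Lemma~\ref{sep} with $t_0=0$ and $t_1=\tau^\ta(s)$. In its second bound, restrict the integral to unit intervals of $\tilde u$ and use \eqref{tube}. Writing $\Phi$ for the drawdown of $\varphi$ on $[0,s]$, we get
\begin{gather}
u-\tilde u\le K\ee s+C\quad\text{as long as }\tilde u\le s-1,\label{lag}\\
\Phi\le\log(1/\eta)+K\ee s+C.\label{draw}
\end{gather}

\smallskip\noindent\emph{Case $\mu_*<0$.}
If $s<v_1$, then $N^\ta_m\le C$. Otherwise $v_k\le s<v_{k+1}=2v_k$ for some $k\ge1$. Then
\[
\Phi\ge\nu(v_k-v_{k-1})/2\ge\nu v_k/4,
\]
and in particular $s\le K\Phi$. The total ascent of $\varphi$ on $[0,s]$ is at most $\nu v_k\le4\Phi$. By \eqref{cost}, each unit of ascent contributes $2\nu$ to the bound for $\log N^\ta_m$, up to a total error $K\ee s+C$. Hence $\log N_m^\ta\le(8\nu+K\ee)\Phi+C$. On the other hand, \eqref{draw} gives $(1-K\ee)\Phi\le\log(1/\eta)+C$. This proves \eqref{goal}.

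\smallskip\noindent\emph{Case $\mu_*>0$.}
If $s_m\le p_1$, then $N^\ta_m\le C$. Otherwise $p_k<s_m\le p_{k+1}$ for some $k\ge1$, and so $p_k\le s\le(1+\ee)v_{k+1}$. The event attached to the $k$th free block holds for $\ta$. Therefore
\[
T^{\ta-\eta_k}<\tau^\ta(p_k)\le\tau^\ta(s)<T^a.
\]
By monotonicity $\eta<\eta_k$, that is, $\log b_k\le\ee\log(1/\eta)$.

Let $x=\min\{s,v_{k+1}\}-p_k$. If the $(k+1)$st dip is among the first $m$ blocks, then $x\ge v_{k+1}/8$. So in any case \eqref{cost} gives
\[
\log N_m^\ta\le\log b_k+(2\nu^2+K\ee)x+C.
\]
Thus \eqref{goal} follows once we show that
\begin{equation}\label{xb}
(\nu-K\sqrt\ee)\,x\le\log(1/\eta)+C.
\end{equation}
This is trivial if $x<3$. If $x\ge\sqrt\ee\,v_{k+1}$, it follows from \eqref{draw}, because $\Phi\ge\nu x$ and $\ee s\le2\sqrt\ee\,x$.

In the remaining case $s=p_k+x$. Put $t_0=\tau^\ta(p_k)$ and $t_1=\tau^\ta(s-1)$. Recall that $p_k\le\frac34v_{k+1}$ and that $v_2$ is large. By \eqref{lag}, both $u$ and $\tilde u$ lie in the $k$th descent throughout $[t_0,t_1]$. For $r\le r'$ in this descent, the events attached to ordinary blocks give
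\[
|\ell(r')-\ell(r)+\nu(r'-r)|\le\ee^2(r'-r+3h),
\]
and likewise for $\tilde\ell$. Now measure $\Delta$ from time $t_0$, as in Lemma~\ref{sep}. Since $\tilde X_{t_0}\ge X_{t_0}$, we obtain
\[
\log(\tilde X/X)\ge c\Delta-K\ee x-C\qquad\text{on }[t_0,t_1].
\]
Apply Lemma~\ref{sep} at $t=\tau^\ta(s-2)$, keeping only the part of the integral where $\tilde u\in[p_k,p_k+1]$. This gives $\nu x\le\log(1/\eta)+K\ee x+C$, which implies \eqref{xb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $0<\alpha<1-\vartheta$, and take $\ee$ so small that $\alpha+\vartheta+K\sqrt\ee<1$. Consider the random measures $\mathfrak m_n(da)=N_n^a\,da$ on $I$. By Lemma~\ref{second}, their energies
\[
\iint|a-\ta|^{-\alpha}\,\mathfrak m_n(da)\,\mathfrak m_n(d\ta)
\]
have bounded expectations. The energy dominates $\mathfrak m_n(I)^2$. By \eqref{first} and the Paley--Zygmund and Markov inequalities, there are $c_1,C_1>0$ such that for each $n$, with probability at least $c_1$, we have $\mathfrak m_n(I)\ge|I|/4$ and the energy is at most $C_1$. Let $\mathcal A$ be the event that this happens for infinitely many $n$. Then $\PP(\mathcal A)\ge c_1$. Also $\mathcal A\in\mathcal F_{t_*}$, because $N_n^a$ vanishes unless $\tau^a(s_n)\le t_*$.

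On $\mathcal A$, a subsequence of $(\mathfrak m_n)$ converges weakly to a nonzero measure of finite energy. By the energy method \cite[Theorem 4.27]{MP}, the support of this measure has dimension at least $\alpha$.

Let $a$ be a point of the support. Along a subsequence there are $a_n\to a$ with $N_n^{a_n}>0$. For fixed $U$, \eqref{tube} and \eqref{lamp} keep $X^{a_n}$ bounded away from $0$ on $[0,\tau^{a_n}(U)]\subset[0,t_*]$. By continuous dependence on the parameter in \eqref{LE}, $\ell^a$ is defined on $[0,\infty)$ and $\ell^{a_n}\to\ell^a$ locally uniformly. So $\ell^a$ satisfies \eqref{tube} on $[0,\infty)$, and $T^a\le t_*$. Since $\varphi(p_k)\ge\nu p_k/3$, we also have $\ell^a(p_k)\to\infty$. By Lemma~\ref{nocurve}, the chain with parameter $a$ is not generated by a curve on $[0,t_*]$.

Finally, let $\mathcal A_j$ be the event $\mathcal A$ for the Brownian motion $t\mapsto2^jB_{4^{-j}t}$. Then $\PP(\limsup\mathcal A_j)\ge c_1$, and by Blumenthal's law this probability is $1$. By scaling, on $\mathcal A_j$ the parameters $a\in I$ whose chain is not generated by a curve on $[0,4^{-j}t_*]$ form a set of dimension at least $\alpha$. The theorem follows by letting $a_*$ and $\alpha$ range over rational numbers, and $I$ over a sequence of intervals shrinking to $a_*$.
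\end{proof}

\end{document}
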